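\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\half}{\tfrac12}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\md}[1]{\ (\operatorname{mod}\,#1)}

\begin{document}
\title{The first moment of $GL_3$ $L$-functions twisted by the Dirichlet characters of a single modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a unitary cuspidal representation of $GL_3$ over $\Q$. We evaluate the mean of $L(\half,\pi\otimes\chi)$ over the primitive characters $\chi$ of one large modulus $q$, with no average over $q$. If $\pi$ is tempered at the finite places, as is the symmetric square of a holomorphic newform, the formula holds for all $q\not\equiv2\md4$ prime to the level. For an arbitrary $\pi$ it holds for almost all primes $q$. As an application we show that a tempered $\pi$ has a non-zero central twist in every high layer of the cyclotomic $\Z_p$-extension, for $p$ prime to the level, and that these central values determine $\pi$.
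\end{abstract}

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $GL_n(\A_\Q)$ of conductor $N$. For $q$ prime to $N$ and $\kappa\in\{0,1\}$, let $\X_\kappa(q)$ be the set of primitive characters $\chi$ modulo $q$ with $\chi(-1)=(-1)^\kappa$. The classical way to produce a twist of $\pi$ whose $L$-function does not vanish at a given point $s$ is to evaluate
$$\frac1{|\X_\kappa(q)|}\sum_{\chi\in\X_\kappa(q)}L(s,\pi\otimes\chi).$$
For $n\le2$ this can be done at $s=\half$, see \cite{Ro} and \cite{LR}. For a general $n$ and a tempered $\pi$ the method covers the half plane $\re s>\frac{n-1}{n+1}$, see Barthel and Ramakrishnan \cite{BR}, and see Nastasescu \cite{Na} for characters of $p$-power order. When $n=3$ this half plane is $\re s>\half$, so it just misses the central point.

This paper has two aims. One is to evaluate the mean above for $n=3$ and $s=\half$. The other is to derive non-vanishing and determination theorems in which the conductor of the twist is prescribed. We begin with what was known.

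Luo \cite{Lu} reached the central point for $GL_3$ by averaging also over $q$, which in his work is a product of two primes of suitable sizes. Radziwi\l\l\ and Yang \cite{RY} carried this approach to $GL_4$. Recently Blomer and Li \cite{BL} obtained an asymptotic formula for $GL_3$ on average over all $q\le Q$, and Li, Li and Lin \cite{LLL} treated a mixed moment of $GL_3$ and $GL_1$ on average over factorable moduli. For a single modulus, asymptotic formulas are available when the $L$-function of degree $3$ is a product of $L$-functions of smaller degree, see for instance \cite{Za} and \cite{Ch}. For a cusp form on $SL_3(\Z)$ and a single prime $q$, Kowalski, Lin, Michel and Sawin \cite{KLMS} bound the mean by $O(q^{2/9+\varepsilon})$. To our knowledge no asymptotic formula for a single modulus was known for a cuspidal $\pi$.

From now on $n=3$. We call $\pi$ \emph{tempered} if it satisfies the Ramanujan conjecture at all the finite places. In Theorem \ref{allq} we prove for such $\pi$ that as $q\to\infty$ through the integers $q\not\equiv2\md4$ prime to $N$,
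\begin{equation}\label{intro}
\frac1{|\X_\kappa(q)|}\sum_{\chi\in\X_\kappa(q)}L(\half,\pi\otimes\chi)=1+O\left(\frac{(\log\log q)^5}{\sqrt{\log q}}\right).
\end{equation}
There are no primitive characters modulo $q$ if $q\equiv2\md4$. Formula \eqref{intro} applies unconditionally to the symmetric square of a holomorphic newform without complex multiplication, and to the cuspidal representations induced from Hecke characters of cubic fields. In Theorem \ref{primes} we drop the temperedness and show that for every $\pi$ the mean is $1+o(1)$ for almost all primes $q$. In Theorem \ref{tower} we restrict the mean to the characters of conductor $p^k$ and of $p$-power order. For tempered cuspidal representations of $GL_3$, this moves the non-vanishing theorem of \cite{Na} to the central point.

Let us explain the proof when $q$ is prime. Write $L(s,\pi)=\sum a(n)n^{-s}$ and cut this series at $q^2Z$, where $Z\le1$. Apart from the main term, the mean consists essentially of the two sums
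$$\sum_{\substack{1<n\le q^2Z\\ n\equiv\pm1\md q}}\frac{a(n)}{\sqrt n}\qquad\text{and}\qquad\frac1{\sqrt q}\sum_{n\le q/Z}\frac{\overline{a(n)}}{\sqrt n}\,\Kl_3(\pm\overline Nn;q),$$
where $\Kl_3$ is the normalized hyper-Kloosterman sum. With absolute values inside, these are of size at most $Z^{1/2}$ and $Z^{-1/2}$ respectively. The product of the two bounds is $1$, and this is why the central point is missed. It also shows that a very small saving is enough, provided that nothing is lost elsewhere, not even a factor $\log q$. We obtain a saving of $\log\log q/\log q$ in the second sum from the multiplicativity of $a(n)$, and then take $Z$ to be a negative power of $\log q$.

Using multiplicativity in this way is an old idea, see Montgomery and Vaughan \cite{MV}, K\'atai \cite{Ka} and Bourgain, Sarnak and Ziegler \cite{BSZ}. Logarithmic savings against trace functions of prime modulus were proven by Korolev and Shparlinski \cite{KS} for bounded multiplicative functions and by Jiang and L\"u \cite{JL} for automorphic coefficients. Our Proposition \ref{bilinear} is a version of these results which is uniform in an arbitrary modulus. At prime powers it rests on Deligne's formula for the change of a Gauss sum under a twist of small conductor.

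Section \ref{prelim} fixes the notation and collects facts on Gauss sums and on the coefficients $a(n)$. In Section \ref{corr} we bound correlations of the function $K_f$ which replaces $\Kl_3$ for a general modulus $f$. These bounds are used in Section \ref{sums} to estimate the sums of $\overline{a(n)}$ against $K_f$. The asymptotic formulas are stated and proven in Section \ref{main}. Section \ref{app} contains the applications and ends with a remark on what is left open.

\section{Preliminaries and preparations}\label{prelim}

\subsection{General notation}
We write $e(x)=\exp(2\pi ix)$. The letters $p$ and $\ell$ denote primes, and $\omega(f)$ is the number of prime divisors of $f$. If $u$ is a unit modulo $f$, its inverse is $\bar u$. A star on a sum over characters restricts it to the primitive ones. For a unit $w$ modulo $f$,
\begin{equation}\label{orth}
\sideset{}{^*}\sum_{\chi\md f}\chi(w)=\sum_{d\mid(f,w-1)}\mu(f/d)\varphi(d).
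\end{equation}
The value at $w=1$ is denoted by $\varphi^*(f)$. Taking $w=-1$ we see that $|\X_\kappa(f)|=\half\varphi^*(f)+O(1)$. If $f$ is large and $f\not\equiv2\md4$, then $\varphi^*(f)\gg f(\log\log f)^{-2}$. We set
$$\Delta(f)=\frac{\log\log(f+15)}{\log(f+15)}.$$
Implied constants may depend on $\pi$ and on $\varepsilon$. Any other dependence is indicated.

\subsection{Gauss sums}
For a primitive character $\chi$ modulo $f$ let
$$g(\chi)=\frac1{\sqrt f}\sum_{b\md f}\chi(b)e(b/f).$$
It has absolute value $1$. If $\chi_1,\chi_2$ are primitive to coprime moduli $f_1,f_2$, then
\begin{equation}\label{gmult}
g(\chi_1\chi_2)=\chi_1(f_2)\chi_2(f_1)g(\chi_1)g(\chi_2).
\end{equation}

Suppose that $f=p^k$ with $k\ge2$, and put $j=\lfloor k/2\rfloor$. Since $2(k-j)\ge k$, the map $t\mapsto1+p^{k-j}t$ embeds $\Z/p^j\Z$ in $(\Z/f\Z)^*$. Hence for each character $\chi$ modulo $f$ there is a unique class $c_\chi$ modulo $p^j$ such that
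\begin{equation}\label{cdef}
\chi(1+p^{k-j}t)=e(-c_\chi t/p^j)\qquad(t\in\Z).
\end{equation}
The character $\chi$ is primitive if and only if $c_\chi$ is a unit. Each class modulo $p^j$ equals $c_\chi$ for exactly $\varphi(f)/p^j$ characters $\chi$.

\begin{lem}\label{twist} (\cite{De}, Lemma 4.16; see also \cite{Sz}, Sections 3 and 4) Let $\chi$ be primitive modulo $p^k$, $k\ge2$, and let $\eta$ be a character modulo $p^j$. Then $c_{\chi\eta}=c_\chi$ and
$$g(\chi\eta)=\eta(c_\chi)g(\chi).$$
\end{lem}
\begin{proof}
The first assertion holds because $k-j\ge j$. In the sum defining $g(\chi)$, replacing $b$ by $b(1+p^{k-j}t)$ multiplies the summand by $e\bigl((b-c_\chi)t/p^j\bigr)$. Averaging over $t$ shows that the sum may be restricted to $b\equiv c_\chi\md{p^j}$. The same is true for $\chi\eta$, and for these $b$ we have $\eta(b)=\eta(c_\chi)$.
\end{proof}

\subsection{The function $K_f$}
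For $f\ge1$ define
$$K_f(n)=\frac{\sqrt f}{\varphi(f)}\sideset{}{^*}\sum_{\chi\md f}g(\chi)^3\,\overline{\chi}(n).$$
This function has period $f$ and vanishes unless $(n,f)=1$. By orthogonality,
\begin{equation}\label{KL2}
\sum_{n\md f}|K_f(n)|^2=\frac{f\varphi^*(f)}{\varphi(f)}\le f.
\end{equation}
By \eqref{gmult}, if $f=f_1f_2$ with $(f_1,f_2)=1$ then
\begin{equation}\label{Kmult}
K_f(n)=K_{f_1}(\bar f_2^{\,3}n)K_{f_2}(\bar f_1^{\,3}n).
\end{equation}
For $p\nmid n$, adding and subtracting the trivial character gives
\begin{equation}\label{Kp}
K_p(n)=\Kl_3(n;p)+\frac1{p(p-1)},\qquad\Kl_3(n;p)=\frac1p\sum_{xyz\equiv n\md p}e\Bigl(\frac{x+y+z}p\Bigr).
\end{equation}
We shall use Deligne's bound $|\Kl_3(n;p)|\le3$ together with the estimate
\begin{equation}\label{BB}
\sum_{n=1}^{p-1}\Kl_3(un;p)\overline{\Kl_3(vn;p)}\,e(hn/p)\ll\sqrt p\qquad(p\nmid uvh),
\end{equation}
in which the constant is absolute. This estimate goes back to the appendix of Birch and Bombieri to \cite{FI1}. For the form \eqref{BB} see \cite{FKM} or \cite{Po}, Section 6.

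\subsection{Automorphic $L$-functions}\label{auto}
Fix a unitary cuspidal automorphic representation $\pi$ of $GL_3(\A_\Q)$ of conductor $N$ and write
$$L(s,\pi)=\sum_{n\ge1}a(n)n^{-s}=\prod_p\prod_{i=1}^3\bigl(1-\alpha_i(p)p^{-s}\bigr)^{-1}.$$
The contragredient $\tilde\pi$ has the coefficients $\overline{a(n)}$. For $p\nmid N$, unitarity implies that the multisets $\{\alpha_i(p)\}$ and $\{1/\overline{\alpha_i(p)}\}$ are equal. By \cite{LRS} and \cite{MS},
\begin{equation}\label{theta}
|\alpha_i(p)|\le p^{2/5}
\end{equation}
for all $p$, and $L(s,\tilde\pi_\infty\otimes\operatorname{sgn}^\kappa)$ has no poles in $\re s>2/5$. If $\pi$ is tempered then $|\alpha_i(p)|\le1$ for all $p$. This is the only consequence of temperedness that we use.

Let $(f,N)=1$ and let $\chi\in\X_\kappa(f)$. The function $L(s,\pi\otimes\chi)=\sum a(n)\chi(n)n^{-s}$ is entire and has polynomial growth in vertical strips. Its functional equation, see \cite{BR}, is
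\begin{equation}\label{FE}
L(s,\pi\otimes\chi)=w\,\chi(N)g(\chi)^3(Nf^3)^{\frac12-s}\gamma_\kappa(s)L(1-s,\tilde\pi\otimes\overline\chi),
\end{equation}
where
$$\gamma_\kappa(s)=\frac{L(1-s,\tilde\pi_\infty\otimes\operatorname{sgn}^\kappa)}{L(s,\pi_\infty\otimes\operatorname{sgn}^\kappa)}.$$
Here $|w|=1$, and $w$ depends only on $\pi$, $f$ and $\kappa$.

Finally, by \cite{JS} and \cite{Sh}, the Rankin--Selberg $L$-function $L^N(s,\pi\times\tilde\pi)$, with the Euler factors at $p\mid N$ removed, has a simple pole at $s=1$ and has no other pole or zero in $\re s\ge1$. For $\re s>1$,
\begin{equation}\label{RS}
\log L^N(s,\pi\times\tilde\pi)=\sum_{p\nmid N}\sum_{k\ge1}\frac{|\alpha_1(p)^k+\alpha_2(p)^k+\alpha_3(p)^k|^2}{kp^{ks}}.
\end{equation}

\subsection{Mean values of the coefficients}
The next lemma is well known, compare \cite{RS}. It does not require temperedness.

\begin{lem}\label{coeff} The following hold.
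\begin{enumerate}
\item For $k\ge1$ we have $|a(p^k)|\ll k^2(1+|a(p)|)p^{2(k-1)/5}$. In particular,
$$\sum_{k\ge2}\frac{|a(p^k)|^2}{p^k}\ll\frac{(1+|a(p)|)^2}{p^{6/5}}.$$
\item For $x\ge3$,
$$\sum_{p\le x}|a(p)|^2\log p\ll x,\qquad\sum_{p\le x}\frac{|a(p)|^2}p=\log\log x+O(1).$$
\item Let $2\le y\le z\le x$. The sum of $|a(n)|^2$ over the $n\le x$ which have no prime factor in $(y,z]$ is $O(x\log y/\log z)$. In particular, $\sum_{n\le x}|a(n)|^2\ll x$.
\item Put $\beta(n)=\prod_{p\mid n}(2+2|a(p)|)$. Then $\beta(n)\ll n^{2/5+\varepsilon}$, and for large $q$,
$$\sum_{d\mid q}\frac{\mu^2(d)\beta(d)}d\ll(\log\log q)^4.$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $M_p=\max_i|\alpha_i(p)|$. If $p\nmid N$ then at most one $\alpha_i(p)$ lies outside the closed unit disc, so $M_p\le|a(p)|+2$. There are finitely many other primes. Thus \eqref{theta} gives
\begin{equation}\label{Mp}
M_p^k\ll(1+|a(p)|)p^{2(k-1)/5}
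\end{equation}
for all $p$. The first item follows, since $|a(p^k)|\le\binom{k+2}2M_p^k$.

The Wiener--Ikehara theorem, applied to the derivative of \eqref{RS}, gives the first bound in the second item. By this bound and \eqref{Mp}, the terms $k\ge2$ in \eqref{RS} contribute $O(1)$ for $s>1$. Hence $\sum_p|a(p)|^2p^{-s}=-\log(s-1)+O(1)$ for $1<s\le2$. Take $s=1+1/\log x$. By the first bound and partial summation, the left side differs from $\sum_{p\le x}|a(p)|^2/p$ by $O(1)$.

For the third item we use Theorem 01 of \cite{HT}. It says that if $\Phi\ge0$ is multiplicative, $\sum_{p\le t}\Phi(p)\log p\le At$ for all $t$, and $\sum_p\sum_{k\ge2}\Phi(p^k)p^{-k}\log p^k\le B$, then
$$\sum_{n\le x}\Phi(n)\le(A+B+1)\frac x{\log x}\sum_{n\le x}\frac{\Phi(n)}n.$$
Let $\Phi(n)$ be $|a(n)|^2$ if $n$ has no prime factor in $(y,z]$, and $0$ otherwise. By the first two items the hypotheses hold with $A,B\ll1$, and
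$$\sum_{n\le x}\frac{\Phi(n)}n\ll\exp\Bigl(\sum_{p\le y}\frac{|a(p)|^2}p+\sum_{z<p\le x}\frac{|a(p)|^2}p\Bigr)\ll\frac{\log y\log x}{\log z}.$$

The bound for $\beta(n)$ follows from \eqref{theta}. The last sum is at most the exponential of $\sum_{p\mid q}(2+2|a(p)|)/p$. Since $2+2|a(p)|\le3+|a(p)|^2$, the primes $p\le\log q$ contribute at most $4\log\log\log q+O(1)$. By Cauchy's inequality the other primes contribute
$$\ll\omega(q)^{1/2}\Bigl(\sum_{p>\log q}\frac{1+|a(p)|^2}{p^2}\Bigr)^{1/2}\ll1.\qedhere$$
\end{proof}

\begin{lem}\label{shiu} Assume that $\pi$ is tempered. For $(b,d)=1$ and $X>0$,
$$\sum_{\substack{d/2<n\le X\\ n\equiv b\md d}}\frac{|a(n)|}{\sqrt n}\ll\frac{\sqrt X}{\varphi(d)}+d^{-1/4}.$$
\end{lem}
\begin{proof}
We have $|a(p^k)|\le3^k$ and $|a(n)|\ll n^\varepsilon$. So the terms with $n\le d^{5/4}$ contribute $O(d^{-3/8+\varepsilon})$. For a non-negative multiplicative function satisfying these two bounds, Shiu's theorem (\cite{Shiu}, Theorem 1) gives, uniformly for $x\ge\max(3,d^{5/4})$,
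$$\sum_{\substack{n\le x\\ n\equiv b\md d}}|a(n)|\ll\frac x{\varphi(d)\log x}\exp\Bigl(\sum_{p\le x}\frac{|a(p)|}p\Bigr).$$
Since $2|a(p)|\le1+|a(p)|^2$, the second item of Lemma \ref{coeff} shows that this is $O(x/\varphi(d))$. Partial summation finishes the proof.
\end{proof}

\section{Correlations of $K_f$}\label{corr}

For units $u,v$ modulo $f$ and $h\in\Z$ define
$$C_f(u,v;h)=\sum_{n\md f}K_f(un)\overline{K_f(vn)}\,e(hn/f).$$
Sums of this kind were studied for general moduli by Heath-Brown \cite{HB}. We need only a weak bound. At higher prime powers it follows quickly from Lemma \ref{twist}, with no exception for $p=2$ or $p=3$.

\begin{lem}\label{pp} If $f=p^k$ with $k\ge2$, then $|C_f(u,v;h)|\le12f^{2/3}(h,f)$.
\end{lem}
\begin{proof}
Put $j=\lfloor k/2\rfloor$. For a unit $c$ modulo $p^j$ let
$$K_{f,c}(n)=\frac{\sqrt f}{\varphi(f)}\sum_{c_\chi=c}g(\chi)^3\,\overline\chi(n),$$
so that $K_f=\sum_cK_{f,c}$. Replace $\chi$ by $\chi\eta$, where $\eta$ is a character modulo $p^j$. Lemma \ref{twist} gives $K_{f,c}(n)=\eta(c^3)\overline\eta(n)K_{f,c}(n)$. Hence
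\begin{equation}\label{supp}
K_{f,c}(n)=0\quad\text{unless}\quad n\equiv c^3\md{p^j}.
\end{equation}
By \eqref{cdef} and by orthogonality,
\begin{equation}\label{equiv}
K_{f,c}\bigl(n(1+p^{k-j}t)\bigr)=e(ct/p^j)K_{f,c}(n),\qquad\sum_{n\md f}|K_{f,c}(n)|^2=p^{k-j}.
\end{equation}

Now $C_f(u,v;h)$ is the sum, over the pairs of units $(c,c')$ modulo $p^j$, of
$$S(c,c')=\sum_{n\md f}K_{f,c}(un)\overline{K_{f,c'}(vn)}\,e(hn/f).$$
Cauchy's inequality and \eqref{equiv} give $|S(c,c')|\le p^{k-j}$. By \eqref{supp}, only the $n$ with $n\equiv\bar uc^3\equiv\bar vc'^3\md{p^j}$ contribute. Therefore the substitution $n\mapsto n(1+p^{k-j}t)$ multiplies $S(c,c')$ by $e\bigl((c-c'+h\bar uc^3)t/p^j\bigr)$. Writing $c'=\lambda c$, we conclude that $S(c,c')=0$ unless
$$\lambda^3\equiv v\bar u,\qquad hc^2\equiv u(\lambda-1)\md{p^j}.$$
The first congruence has at most $3$ solutions $\lambda$. Given $\lambda$, the second one has no solution or determines $c^2$ modulo $p^j/(h,p^j)$. A unit has at most $4$ square roots modulo a prime power, so there are at most $4(h,p^j)$ values of $c$. The lemma follows since $k-j\le2k/3$.
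\end{proof}

\begin{prop}\label{incomplete} Let $f\ge1$, let $u,v$ be units modulo $f$ and let $x>0$. Then
$$\sum_{n\le x}K_f(un)\overline{K_f(vn)}=\frac x{\varphi(f)}\sideset{}{^*}\sum_{\chi\md f}\chi(v\bar u)+O(f^{3/4}).$$
The main term is at most $x(f,u-v)/\varphi(f)$ in absolute value. For $u=v$ it equals $\rho x$, where $\rho=\varphi^*(f)/\varphi(f)\le1$.
\end{prop}
\begin{proof}
If $p\nmid h$ then $C_p(u,v;h)\ll\sqrt p$ by \eqref{Kp} and \eqref{BB}. If $p\mid h$ then $|C_p(u,v;h)|\le p$ by \eqref{KL2}. By \eqref{Kmult} and the Chinese remainder theorem, $C_f(u,v;h)$ is a product of sums of the same kind over the prime powers exactly dividing $f$, in which $u,v,h$ are multiplied by units. Together with Lemma \ref{pp} this shows that
$$C_f(u,v;h)\ll f^{2/3+\varepsilon}(h,f).$$
By Fourier inversion modulo $f$, the sum in the proposition equals
$$\frac{\lfloor x\rfloor}fC_f(u,v;0)+O\Bigl(\sum_{0<|h|\le f/2}\frac{|C_f(u,v;h)|}{|h|}\Bigr).$$
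The error is $O(f^{3/4})$ because $\sum_{1\le h\le f}(h,f)/h\ll f^\varepsilon$. By orthogonality,
$$C_f(u,v;0)=\frac f{\varphi(f)}\sideset{}{^*}\sum_{\chi\md f}\chi(v\bar u).$$
This has absolute value at most $f$, so we may replace $\lfloor x\rfloor$ by $x$. The assertions about the main term follow from \eqref{orth}.
\end{proof}

\section{Sums of the coefficients against $K_f$}\label{sums}

In this section $\pi$ is not assumed to be tempered.

\begin{prop}\label{bilinear} For $f\ge1$, a unit $u$ modulo $f$ and $x\ge1$,
$$\sum_{n\le x}\overline{a(n)}K_f(un)\ll x\Delta(f)+x^{1/2}f^{9/20}.$$
\end{prop}
\begin{proof}
By Cauchy's inequality, Lemma \ref{coeff} and Proposition \ref{incomplete}, the sum is $O\bigl(x^{1/2}(x+f^{3/4})^{1/2}\bigr)$. This suffices if $f$ is bounded or if $x\le f^{9/10}$. So we assume that $f$ is large and that $x>f^{9/10}$. Put
$$y=(\log f)^2,\qquad z=f^{1/50},$$
and note that
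\begin{equation}\label{room}
z^2f^{3/4}\le xf^{-1/10}.
\end{equation}
Let $\cP$ be the set of primes in $(y,z]$ which do not divide $f$, and let $\nu(n)$ be the number of primes of $\cP$ dividing $n$. We write $K$ for $K_f$.

\medskip\noindent\emph{The terms with $\nu(n)=0$.} Only the $n$ prime to $f$ contribute, and these have no prime factor in $(y,z]$. By Lemma \ref{coeff} the sum of $|a(n)|^2$ over them is $O(x\Delta(f))$. We claim that also
\begin{equation}\label{sieve}
\sum_{n\le x,\ \nu(n)=0}|K(un)|^2\ll x\Delta(f).
\end{equation}
Let $P$ be the product of the primes of $\cP$. For $d\mid P$, Proposition \ref{incomplete} gives
$$\sum_{n\le x,\ d\mid n}|K(un)|^2=\frac{\rho x}d+O(f^{3/4}).$$
We apply Selberg's sieve (\cite{FI2}, Chapter 7), whose weights are supported on $d\le z$ and bounded by $1$. It bounds the left side of \eqref{sieve} by $\rho x/G+O(z^2f^{3/4})$, where
$$G=\sum_{d\le z,\ d\mid P}\frac1{\varphi(d)}\ \ge\ \log z\prod_{p\le z,\ p\notin\cP}\Bigl(1-\frac1p\Bigr)\ \gg\ \frac{\log z}{\log y}.$$
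In the last step we used that $f$ has at most $\log f$ prime factors greater than $y$. In view of \eqref{room} this proves \eqref{sieve}. By Cauchy's inequality, the terms with $\nu(n)=0$ contribute $O(x\Delta(f))$.

\medskip\noindent\emph{The terms with $\nu(n)\ge1$.} Following Ramar\'e, we give the weight $1/\nu(n)$ to each factorization $n=\ell m$ with $\ell\in\cP$. If $\ell\nmid m$ then $a(n)=a(\ell)a(m)$ and $\nu(n)=1+\nu(m)$. So these terms contribute $B+O(R)$, where
$$B=\sum_{\ell\in\cP}\sum_{m\le x/\ell}\frac{\overline{a(\ell)a(m)}}{1+\nu(m)}K(u\ell m),$$
$$R=\sum_{\ell\in\cP}\ \sum_{m\le x/\ell,\ \ell\mid m}\bigl(|a(\ell m)|+|a(\ell)a(m)|\bigr)|K(u\ell m)|.$$

We first bound $R$. Fix $\ell\in\cP$ and let $m$ run as in the inner sum. By Proposition \ref{incomplete} and \eqref{room} we have $\sum_m|K(u\ell m)|^2\ll x/\ell^2$. Extracting the exact power of $\ell$ from $m$, and using Lemma \ref{coeff} and $a(\ell)\ll\ell^{2/5}$, we get
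$$\sum_m\bigl(|a(\ell m)|^2+|a(\ell)a(m)|^2\bigr)\ll x\sum_{k\ge2}\frac{|a(\ell^k)|^2}{\ell^k}+\frac{x|a(\ell)|^2}\ell\sum_{k\ge1}\frac{|a(\ell^k)|^2}{\ell^k}\ll\frac{x(1+|a(\ell)|)^2}{\ell^{6/5}}.$$
Hence
$$R\ll x\sum_{\ell>y}\frac{1+|a(\ell)|}{\ell^{8/5}}\ll xy^{-3/5}\ll x\Delta(f).$$

It remains to bound $B$. For $L=2^iy\le z$, $i\ge0$, let $B_L$ be the part of $B$ with $L<\ell\le2L$. Cauchy's inequality in the variable $m$ gives
$$|B_L|^2\ll\frac xL\sum_{\substack{\ell_1,\ell_2\in\cP\\ L<\ell_1,\ell_2\le2L}}|a(\ell_1)a(\ell_2)|\,\Bigl|\sum_{m\le x/\max(\ell_1,\ell_2)}K(u\ell_1m)\overline{K(u\ell_2m)}\Bigr|.$$
We apply Proposition \ref{incomplete} to the inner sum. If $\ell_1=\ell_2$ it is $O(x/L)$, by \eqref{room}. If $\ell_1\ne\ell_2$ then $(f,\ell_1-\ell_2)\le L$, and it is $O(x/\varphi(f)+f^{3/4})$. The sums of $|a(\ell)|$ and of $|a(\ell)|^2$ over $\ell\le2L$ are $O(L)$. Therefore
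$$|B_L|^2\ll\frac{x^2}L+xL\Bigl(\frac x{\varphi(f)}+f^{3/4}\Bigr)\ll x^2\bigl(L^{-1}+f^{-1/10}\bigr).$$
Summing over $L$ we obtain $B\ll x(y^{-1/2}+f^{-1/20}\log f)\ll x\Delta(f)$.
\end{proof}

Fix a smooth function $V:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\half]$ and vanishes on $[1,\infty)$. For a Dirichlet character $\chi$ and $X>0$ put
$$A(\chi,X)=\sum_{n\ge1}\frac{a(n)\chi(n)}{\sqrt n}V\Bigl(\frac nX\Bigr).$$
For $(f,N)=1$ and a unit $u$ modulo $f$, define
$$E_\kappa(f,u,X)=\sum_{\chi\in\X_\kappa(f)}\overline\chi(u)\Bigl(L(\half,\pi\otimes\chi)-A(\chi,X)\Bigr).$$

\begin{lem}\label{dual} Uniformly in $f$, $u$ and $X$,
$$E_\kappa(f,u,X)\ll\frac{f^2\Delta(f)}{\sqrt X}+f^{19/20}\log\Bigl(2+\frac{f^3}X\Bigr).$$
\end{lem}
\begin{proof}
The Mellin transform $\widetilde V(s)=\int_0^\infty V(t)t^{s-1}dt$ continues to $\C$ and decays rapidly in vertical strips. Its only pole is a simple pole at $0$, with residue $1$. For $\chi\in\X_\kappa(f)$ we have
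$$A(\chi,X)=\frac1{2\pi i}\int_{(2)}L(\half+s,\pi\otimes\chi)\widetilde V(s)X^s\,ds.$$
Move the contour to $\re s=-2$, change $s$ to $-s$ and apply \eqref{FE}. With $Y=Nf^3/X$ this gives
$$L(\half,\pi\otimes\chi)-A(\chi,X)=w\,\chi(N)g(\chi)^3\sum_{n\ge1}\frac{\overline{a(n)}\,\overline\chi(n)}{\sqrt n}W\Bigl(\frac nY\Bigr),$$
where
$$W(t)=-\frac1{2\pi i}\int_{(2)}\widetilde V(-s)\gamma_\kappa(\half-s)t^{-s}\,ds.$$
The function $\gamma_\kappa(\half-s)$ is holomorphic for $\re s>-1/10$ and has polynomial growth in vertical strips. Moving the contour to $\re s=-1/20$ or to $\re s=1$, we find that
$$|W(t)|+t|W'(t)|\ll\min(1,1/t).$$

We now sum over $\chi$, detecting the parity by $\half\bigl(1+(-1)^\kappa\chi(-1)\bigr)$. The result is
$$E_\kappa(f,u,X)=\frac{w\,\varphi(f)}{2\sqrt f}\sum_\pm(\pm1)^\kappa\sum_{n\ge1}\frac{\overline{a(n)}}{\sqrt n}K_f(\pm u\overline Nn)W\Bigl(\frac nY\Bigr).$$
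By partial summation and Proposition \ref{bilinear}, the sum over $n$ is
$$\ll\int_1^\infty\bigl(x\Delta(f)+x^{1/2}f^{9/20}\bigr)x^{-3/2}\min\Bigl(1,\frac Yx\Bigr)dx\ll\Delta(f)\sqrt Y+f^{9/20}\log(2+Y).\qedhere$$
\end{proof}

\section{Main results}\label{main}

Let $(q,N)=1$ and let $m$ be prime to $q$. We study the twisted moment
$$M_\kappa(q,m)=\sum_{\chi\in\X_\kappa(q)}\overline\chi(m)L(\half,\pi\otimes\chi).$$
For $d\mid q$ and $Z>0$ put
$$D(d)=\sum_\pm(\pm1)^\kappa\sum_{\substack{n\equiv\pm m\md d\\ (n,q)=1}}\frac{a(n)}{\sqrt n}V\Bigl(\frac n{d^2Z}\Bigr).$$
The point at which we cut the series depends on $d$. If the same point were used for all the divisors of $q$, a factor $2^{\omega(q)}$ would be lost, and we could not treat moduli with many prime factors.

\begin{prop}\label{formula} Let $\pi$ be arbitrary, let $q$ be large and let $(\log q)^{-2}\le Z\le1$. Uniformly in $m$ and $Z$,
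$$M_\kappa(q,m)=\frac12\sum_{d\mid q}\mu(q/d)\varphi(d)D(d)+O\left(\frac{q(\log\log q)^5}{\sqrt Z\,\log q}\right).$$
\end{prop}
\begin{proof}
Let $\chi$ be a character modulo $q$, induced by a primitive character $\chi^*$ of conductor $f$. Denote by $L_q(s,\chi)$ the continuation of $\sum a(n)\chi(n)n^{-s}$. Define $b_f(r)$ by
$$\sum_rb_f(r)r^{-s}=\prod_{p\mid q,\ p\nmid f}\ \prod_{i=1}^3\bigl(1-\alpha_i(p)p^{-s}\bigr).$$
It is supported on divisors of $q^3$ which are prime to $f$. The sequence $a\chi$ is the Dirichlet convolution of $b_f\chi^*$ and $a\chi^*$. Therefore
\begin{equation}\label{conv}
L_q(\half,\chi)-A(\chi,X)=\sum_r\frac{b_f(r)\chi^*(r)}{\sqrt r}\Bigl(L(\half,\pi\otimes\chi^*)-A(\chi^*,X/r)\Bigr).
\end{equation}
If $p\mid q$ and $p\nmid f$, then $p\nmid N$, and unitarity gives $|b_f(p)|=|b_f(p^2)|=|a(p)|$ and $|b_f(p^3)|=1$. From this and from \eqref{theta} we get
\begin{equation}\label{bbound}
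\sum_r|b_f(r)|\le\beta(q/f),\qquad\sum_r\frac{|b_f(r)|}{\sqrt r}\le8^{\omega(q)}\ll q^\varepsilon.
\end{equation}

For $d\mid q$, let $S(d)$ be the sum of $\overline\chi(m)L_q(\half,\chi)$ over the characters $\chi$ modulo $q$ of parity $\kappa$ whose conductor divides $d$. By M\"obius inversion,
$$M_\kappa(q,m)=\sum_{d\mid q}\mu(q/d)S(d).$$
Apply \eqref{conv} with $X=d^2Z$ to each term of $S(d)$. By orthogonality modulo $d$,
$$S(d)=\frac{\varphi(d)}2D(d)+\sum_{f\mid d}\sum_r\frac{b_f(r)}{\sqrt r}E_\kappa\bigl(f,m\bar r,d^2Z/r\bigr).$$
By Lemma \ref{dual} and \eqref{bbound}, the error in the proposition is
$$\ll\frac1{\sqrt Z}\sum_{d\mid q}\mu^2(q/d)\sum_{f\mid d}\frac{\beta(q/f)f^2\Delta(f)}d+q^{19/20+\varepsilon}.$$
In the double sum, the terms with $f<\sqrt q$ contribute $O(q^{9/10+\varepsilon})$, since $\beta(q/f)\ll q^{2/5+\varepsilon}$ and $f^2/d\le f$. In the other terms $\Delta(f)\ll\Delta(q)$. Write $q=d_1d$ and $d=d_2f$, so that $f^2/d=q/(d_1d_2^2)$ and $\beta(q/f)\le\beta(d_1)\beta(d_2)$. By the last item of Lemma \ref{coeff} these terms contribute
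$$\ll q\Delta(q)\sum_{d_1\mid q}\frac{\mu^2(d_1)\beta(d_1)}{d_1}\sum_{d_2\ge1}\frac{\beta(d_2)}{d_2^2}\ll q\Delta(q)(\log\log q)^4.\qedhere$$
\end{proof}

In the three theorems below $m$ is a fixed positive integer, and the implied constants may depend on it.

\begin{thm}\label{allq} Assume that $\pi$ is tempered. For all large $q$ prime to $mN$,
$$M_\kappa(q,m)=\frac{\varphi^*(q)}2\,\frac{a(m)}{\sqrt m}+O\left(\frac{q(\log\log q)^3}{\sqrt{\log q}}\right).$$
In particular, \eqref{intro} holds.
\end{thm}
\begin{proof}
We use Proposition \ref{formula} with $Z=(\log\log q)^4/\log q$. The error term there is then of the required size.

Let $d\mid q$ with $d\ge\log q$. For large $q$ we have $d>2m$ and $d^2Z\ge2m$. So $n=m$ contributes $a(m)/\sqrt m$ to $D(d)$, and all the other terms have $n>d/2$. By Lemma \ref{shiu},
$$\varphi(d)D(d)=\varphi(d)\frac{a(m)}{\sqrt m}+O\bigl(d\sqrt Z+d^{3/4}\bigr).$$
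If $d<\log q$, both $\varphi(d)D(d)$ and $\varphi(d)a(m)/\sqrt m$ are $O\bigl((\log q)^2\bigr)$. Since
$$\sum_{d\mid q}\mu(q/d)\varphi(d)=\varphi^*(q),\qquad\sum_{d\mid q}\mu^2(q/d)\,d\ll q\log\log q,$$
we obtain the main term, with an error $O(q\sqrt Z\log\log q+q^{3/4+\varepsilon})$. This is again of the required size. For \eqref{intro} take $m=1$ and recall that $\varphi^*(q)\gg q(\log\log q)^{-2}$.
\end{proof}

\begin{thm}\label{primes} Let $\pi$ be any unitary cuspidal automorphic representation of $GL_3(\A_\Q)$. For large $Q$,
$$\sum_{\substack{Q<q\le2Q\\ q\text{ prime}}}\left|\frac2qM_\kappa(q,m)-\frac{a(m)}{\sqrt m}\right|\ll\frac Q{\log Q}\cdot\frac{(\log\log Q)^5}{(\log Q)^{1/4}}.$$
\end{thm}
\begin{proof}
Take $Z=(\log Q)^{-3/2}$ in Proposition \ref{formula}. As $Z\le1$ we have $D(1)=0$. So for each prime $q$ in the sum,
$$\frac2qM_\kappa(q,m)=\Bigl(1-\frac1q\Bigr)D(q)+O\left(\frac{(\log\log Q)^5}{(\log Q)^{1/4}}\right).$$
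For $n>Q/2$, let $r(n)$ be the number of primes in $(Q,2Q]$ dividing $n-m$ plus the number of those dividing $n+m$. Then
\begin{equation}\label{avg}
\sum_q\left|D(q)-\frac{a(m)}{\sqrt m}\right|\le\sum_{Q/2<n\le4Q^2Z}\frac{|a(n)|r(n)}{\sqrt n}.
\end{equation}
In this range $0<n\pm m<Q^3$, so $r(n)\le4$. For $Q/2<x\le4Q^2Z$ it follows that
$$\sum_{Q/2<n\le x}r(n)^2\ll\sum_q\Bigl(\frac xq+1\Bigr)\ll\frac x{\log Q}.$$
By Cauchy's inequality and Lemma \ref{coeff}, the sum of $|a(n)|r(n)$ over $Q/2<n\le x$ is $O(x/\sqrt{\log Q})$. By partial summation, the right side of \eqref{avg} is
$$\ll Q\sqrt{Z/\log Q}=Q(\log Q)^{-5/4}.$$
The theorem follows.
\end{proof}

Fix a prime $p$. Let $T$ be the torsion subgroup of $\Z_p^*$, and let $\Y(p^k)$ be the set of primitive characters modulo $p^k$ which are trivial on $T$. These are the characters of conductor $p^k$ of the cyclotomic $\Z_p$-extension of $\Q$. For $k\ge3$ their number is $\varphi^*(p^k)/|T|$.

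\begin{thm}\label{tower} Assume that $\pi$ is tempered and that $p\nmid mN$. As $k\to\infty$,
$$\frac1{|\Y(p^k)|}\sum_{\chi\in\Y(p^k)}\overline\chi(m)L(\half,\pi\otimes\chi)=\frac{a(m)}{\sqrt m}+O_p\left(\frac{(\log k)^3}{\sqrt k}\right).$$
\end{thm}
\begin{proof}
Put $q=p^k$, so that $\varphi^*(q)\ge q/4$. The sum over $\chi$ equals
$$\frac1{|T|}\sum_{\zeta\in T}M_0(q,\zeta m),$$
where $\zeta m$ is read modulo $q$. By Theorem \ref{allq}, the two terms $\zeta=\pm1$ give the main term with an admissible error.

Let $\zeta\ne\pm1$. Then $p\ge5$ and $\zeta^{p-1}=1$. Apply Proposition \ref{formula} to $M_0(q,\zeta m)$, with the same $Z$ as in the proof of Theorem \ref{allq}. Only $d=q$ and $d=q/p$ occur. Suppose that $n\ge1$ and $n\equiv\pm\zeta m\md d$. For large $k$ we have $n\ne m$ and $d>m^{p-1}$. Since $d$ divides $n^{p-1}-m^{p-1}$, it follows that $n>d^{1/(p-1)}$. At most two terms of $D(d)$ have $n\le d/2$, and each of them is $O(n^{-1/4})$. With Lemma \ref{shiu} we get
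$$\varphi(d)D(d)\ll d\sqrt Z+d^{\,1-\frac1{4(p-1)}}.$$
Hence $M_0(q,\zeta m)\ll_pq(\log k)^3/\sqrt k$, as required.
\end{proof}

\section{An application to non-vanishing and determination}\label{app}

\subsection{Twists of prescribed conductor}

\begin{cor}\label{nonvan} Let $\pi$ be a unitary cuspidal automorphic representation of $GL_3(\A_\Q)$ of conductor $N$, and let $\kappa\in\{0,1\}$.
\begin{enumerate}
\item For all but $O\bigl(Q(\log Q)^{-5/4+\varepsilon}\bigr)$ of the primes $q\in(Q,2Q]$, there is $\chi\in\X_\kappa(q)$ with $L(\half,\pi\otimes\chi)\ne0$.
\item If $\pi$ is tempered, there is such a $\chi$ for every large $q\not\equiv2\md4$ prime to $N$.
\item If $\pi$ is tempered and $p\nmid N$, then for every large $k$ there is $\chi\in\Y(p^k)$ with $L(\half,\pi\otimes\chi)\ne0$.
\end{enumerate}
\end{cor}
\begin{proof}
Take $m=1$ in Theorems \ref{primes}, \ref{allq} and \ref{tower} respectively.
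\end{proof}

Replacing $\pi$ by $\pi\otimes|\det|^{it}$ gives the same results at any fixed point of the critical line.

There are two families of examples to which the last two items apply. Let $F$ be a holomorphic newform of weight at least $2$ without complex multiplication. Its symmetric square lift is cuspidal by Gelbart and Jacquet \cite{GJ}. It is tempered because the local components of $F$ are tempered, by Deligne's theorem. Next, let $E$ be a cubic field, not necessarily normal, and let $\psi$ be a unitary Hecke character of $E$ which does not factor through the norm to $\Q$. The representation of the Weil group of $\Q$ induced from $\psi$ is irreducible. By Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} it corresponds to a cuspidal $\pi$, which is tempered. We therefore obtain the following unconditional result.

\begin{cor} Let $F$, $E$ and $\psi$ be as above.
\begin{enumerate}
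\item If $p$ does not divide the level of $F$, then for every large $k$ there is $\chi\in\Y(p^k)$ with $L(\half,\operatorname{Sym}^2F\otimes\chi)\ne0$.
\item If $p$ is unramified in $E$ and prime to the conductor of $\psi$, then for every large $k$ there is $\chi\in\Y(p^k)$ with $L\bigl(\half,\psi\cdot(\chi\circ N_{E/\Q})\bigr)\ne0$.
\end{enumerate}
\end{cor}

\subsection{Determination by central values}
Luo and Ramakrishnan \cite{LR} showed that a holomorphic newform is determined by the central values of its twists by characters of $p$-power conductor. For $GL_3$, results at the central point were obtained by Chinta and Diaconu \cite{CD} with quadratic twists, and by Munshi and Sengupta \cite{MuSe} with an average over the modulus. In \cite{Na} the characters have $p$-power order, but the point lies to the right of the center.

\begin{cor} Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $GL_3(\A_\Q)$ and let $c\in\C$. Suppose that
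\begin{equation}\label{same}
L(\half,\pi\otimes\chi)=c\,L(\half,\pi'\otimes\chi)
\end{equation}
for all $\chi$ in one of the following sets.
\begin{enumerate}
\item The union of the $\X_0(q)$, where $q$ runs over a set of primes of positive upper density in the primes.
\item The union of infinitely many of the $\Y(p^k)$, where $p$ is a fixed prime which divides neither conductor. In this case assume also that $\pi$ and $\pi'$ are tempered.
\end{enumerate}
Then $c=1$ and $\pi\simeq\pi'$.
\end{cor}
\begin{proof}
Let $a'(n)$ be the coefficients of $\pi'$. Multiply \eqref{same} by $\overline\chi(m)$ and average over $\chi$. In the first case there are arbitrarily large $Q$ for which $(Q,2Q]$ contains $\gg Q/\log Q$ primes of the given set. So Theorem \ref{primes} gives $a(m)=ca'(m)$ for all $m$. In the second case Theorem \ref{tower} gives the same equality for all $m$ prime to $p$. Taking $m=1$ we get $c=1$. Thus the Euler factors of $\pi$ and $\pi'$ agree outside a finite set of primes, and $\pi\simeq\pi'$ by the strong multiplicity one theorem \cite{JS}.
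\end{proof}

\subsection{A remark on the non-tempered case}
For a representation which is not known to be tempered we have proven the asymptotic formula for almost all prime moduli, but not for all moduli. Temperedness enters only through upper bounds for $|a(n)|$ along a single arithmetic progression, as in Lemma \ref{shiu}. Proposition \ref{formula} is unconditional, so a bound of that kind is all that is missing. We also note that, unlike \cite{Lu} and \cite{BL}, our error terms save only a power of a logarithm. In Proposition \ref{bilinear} the terms in which $n$ is prime are estimated by their absolute values, so this method cannot give a power saving.

\end{document}
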